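\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{fullpage}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{prop*}{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Aff}{\operatorname{Aff}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hr}{\overline{H}{}^1}

\begin{document}

\title{Maximal symmetry and envelopes of polycyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the locally compact groups which contain a given virtually polycyclic group as a lattice: all of them act properly and cocompactly by isometries on one and the same solvmanifold. The metric is the maximally symmetric one found by Jablonski. We also classify the groups commable to a unimodular solvable Lie group. Finally, we show that a cocompact envelope of a cocompact lattice in any connected Lie group is itself a Lie group, up to a compact kernel.
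\end{abstract}

\maketitle

\section{Introduction}

A finitely generated group $\Gamma$ acts properly and cocompactly on many spaces, and one may wonder whether one of them is more symmetric than all the others. Up to a finite kernel, $\Gamma$ is a lattice in the isometry group of each such space. The question is thus part of a problem studied by Furman \cite{Fur1}: describe all locally compact groups which contain $\Gamma$ as a lattice, cocompact or not. These groups are called the \textit{envelopes} of $\Gamma$.

Envelopes of one group can look quite different from each other. A free group of rank two is a lattice both in $PSL_2(\R)$ and in the automorphism group of a tree. Even a solvable group can have envelopes which are far from Lie groups: the Baumslag--Solitar group $BS(1,2)$ is a lattice in $(\R\times\mathbb Q_2)\rtimes \Z$. To compare envelopes, we use the language of Cornulier \cite{Cor1}.

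\begin{defin}
A homomorphism of locally compact groups is copci if it is continuous and proper and has cocompact image. Two groups are commable if they are joined by a finite chain of copci homomorphisms, pointing in either direction. We call $U$ a maximal symmetry group for $\Gamma$ if every envelope of $\Gamma$, including $\Gamma$ itself, has a copci homomorphism to $U$.
\end{defin}

For irreducible lattices in semi-simple groups, the envelopes were found by Furman \cite{Fur1} and Bader--Furman--Sauer \cite{BFS}. The general theory in \cite{BFS} assumes that $\Gamma$ has no infinite amenable commensurated subgroup. It therefore excludes polycyclic groups, and more generally lattices with an infinite radical.

On the solvable side, the case of polynomial growth is covered by the work of Trofimov \cite{Tro} and Losert \cite{Los}. In exponential growth, the closest result is due to Dymarz \cite{Dym}. She found the cocompact envelopes of certain solvable groups, among them the lattices in $Sol$ and other abelian-by-cyclic groups, using a description of their quasi-isometries. Discrete groups of isometries of solvable Lie groups were treated by Wilking \cite{Wil}, and transitive ones in \cite{GW,CKLNO}. To our knowledge, the envelopes of a general polycyclic group were not known.

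Jablonski \cite{Jab} proved that a simply-connected, unimodular solvable Lie group has a left-invariant metric whose isometry group contains, up to conjugation, that of any other left-invariant metric. Our main result says that this group is maximal in a much larger class.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a virtually polycyclic group. There is a simply-connected, unimodular, completely solvable Lie group $S$, unique up to isomorphism, and a left-invariant metric $g$ on $S$ such that $\Isom(S,g)$ is a maximal symmetry group for $\Gamma$. Moreover, $\Gamma$ is cocompact in each envelope $G$, and the copci homomorphism $G\to \Isom(S,g)$ is unique up to conjugation by an affine map of $S$.
\end{thm}

Thus every envelope is a compact extension of a closed subgroup of $\Isom(S,g)$ which contains the image of $\Gamma$. Lattices in general solvable locally compact groups need not be cocompact \cite{BCGM}. The same method classifies whole commability classes.

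\begin{thm}\label{thm:comm}
Let $S$ be a simply-connected, completely solvable Lie group and let $K$ be a maximal compact subgroup of $\Aut(S)$.
\begin{enumerate}
\item If $G$ is joined to $S$ by a chain of copci homomorphisms between amenable groups, then $G$ has a copci homomorphism to $S\rtimes K$.
\item If $S$ is unimodular, then a locally compact group is commable to $S$ if and only if it has a copci homomorphism to $S\rtimes K$. Any simply-connected, completely solvable group commable to $S$ is isomorphic to $S$.
\end{enumerate}
\end{thm}

Cornulier conjectured that quasi-isometric completely solvable groups are isomorphic \cite{Cor2}. Commable groups are quasi-isometric, so (2) proves the commability form of his conjecture for unimodular groups. A recent preprint \cite{OAI} shows that finitely generated groups quasi-isometric to polycyclic groups are virtually polycyclic. That statement concerns discrete groups and allows the ambient Lie group to change; we do not use it.

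We next remove the restriction on the radical in \cite{BFS}, for radicals which are virtually polycyclic.

\begin{thm}\label{thm:radical}
Let $\Gamma$ be a countable group whose amenable radical $P$ is virtually polycyclic, and suppose that every commensurated amenable subgroup of $\Gamma/P$ is finite. Let $G$ be an envelope of $\Gamma$ with amenable radical $A$. Then $\Gamma\cap A=P$, the group $P$ is a cocompact lattice in $A$, and $\Gamma/P$ is a lattice in $G/A$.
\end{thm}

\begin{cor}\label{cor:lie}
Let $\Gamma$ be a lattice in a connected Lie group $L$, and let $\bar L$ be the quotient of $L$ by its amenable radical. Then Theorem \ref{thm:radical} applies to $\Gamma$. An envelope $G$ of $\Gamma$ has a compact normal subgroup with Lie quotient in each of the following cases:
\begin{enumerate}
\item $\Gamma$ is cocompact in both $L$ and $G$;
\item $\bar L\not\cong PSL_2(\R)$ and the image of $\Gamma$ in $\bar L$ is irreducible.
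\end{enumerate}
\end{cor}

In the terminology of \cite{MSSW}, case (1) shows that cocompact lattices in arbitrary connected Lie groups are graphically discrete. Here is a concrete consequence.

\begin{cor}\label{cor:cayley}
Let $\Gamma$ be torsion-free, and either virtually polycyclic or a cocompact lattice in a connected Lie group. Then the automorphism group of every Cayley graph of $\Gamma$, for a finite generating set, has finite vertex stabilizers.
\end{cor}

Our strategy comes from \cite{Jab}. There one separates the compact parts from the operators $\ad X$, shows that the remaining completely solvable group $S$ does not depend on any choices, and concludes by the conjugacy of maximal compact subgroups of $\Aut(S)$. We carry this out for groups with infinitely many components, where the uniqueness of $S$ is also what drives its construction. For this to apply, envelopes must first be shown to be Lie groups up to a compact kernel. That is a consequence of the following statement, which needs no assumption on $G$ (see Proposition \ref{prop:components}).

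\begin{prop*}
Suppose a locally compact group $G$ has a closed cocompact subgroup which is a Lie group with virtually polycyclic group of components. Then $G$, modulo a compact normal subgroup, is again such a Lie group.
\end{prop*}

Its proof uses reduced cohomology, in the way Shalom \cite{Sh2} used it to produce virtual homomorphisms to $\Z$.

We do not settle Cornulier's conjecture for quasi-isometries. We also leave open whether two non-unimodular completely solvable groups must be isomorphic when they are commable through non-amenable groups.

\section{Preliminaries}\label{sec:prelim}

Throughout, locally compact groups are second countable and completely solvable groups are simply-connected. We write $G^\circ$ for the identity component of $G$. A subgroup is \textit{commensurated} if it is commensurable with each of its conjugates. The \textit{amenable radical} is the largest closed amenable normal subgroup.

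\subsection{Cocompact and cofinite subgroups}
A closed subgroup $H<G$ is \textit{cofinite} if $G/H$ carries a finite invariant measure. For closed subgroups $H_1<H_2<G$, the group $H_1$ is cofinite in $G$ if and only if $H_1$ is cofinite in $H_2$ and $H_2$ is cofinite in $G$ \cite[Ch.~I]{Rag}. We recall some further standard facts.

\begin{lemma}\label{lem:cofinite}
Let $H<G$ be closed.
\begin{enumerate}
\item If $H$ is cocompact, and either $H$ is unimodular or $G$ is amenable, then $H$ is cofinite.
\item If $H$ is cofinite, then $H$ is amenable if and only if $G$ is, and $H$ is unimodular if and only if $G$ is.
\end{enumerate}
In particular, being amenable and unimodular is invariant under commability.
\end{lemma}

For (1), an amenable group preserves a probability measure on the compact space $G/H$. If instead $H$ is unimodular, then $G/H$ has a relatively invariant measure, and its multiplier is trivial because the total mass is finite.

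\subsection{Completely solvable groups}
Let $S$ be completely solvable. Every connected subgroup $S_1<S$ is closed and completely solvable, and $S/S_1$ is diffeomorphic to a Euclidean space. So $S$ has no non-trivial compact subgroup and no proper connected cocompact subgroup. The group $\Aff(S)=S\rtimes\Aut(S)$ acts faithfully on $S$. An \textit{affine isomorphism} $S\to S'$ is an isomorphism followed by a translation.

\begin{defin}
A model of a locally compact group $G$ on $S$ is a copci homomorphism $G\to S\rtimes K$, where $K$ is a compact subgroup of $\Aut(S)$.
\end{defin}

Every compact subgroup of $S\rtimes K$ is conjugate into $K$ by an element of $S$. As $\Aut(S)$ has finitely many components, its maximal compact subgroups are all conjugate. Hence, after conjugating a model, we may take $K$ to be any prescribed maximal compact subgroup. We also use the splitting theorem: if a Lie group has a closed, cocompact, normal subgroup $R$ which is simply-connected and solvable, then it equals $R\rtimes C$ with $C$ compact.

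\begin{thm}[Gordon--Wilson \cite{GW}]\label{thm:GW}
If $S$ is completely solvable and unimodular, and $g$ is left-invariant, then $\Isom(S,g)=S\rtimes(\Aut(\mathfrak s)\cap O(g))$.
\end{thm}

For $g$ invariant under a maximal compact subgroup $K<\Aut(S)$, this gives $\Isom(S,g)=S\rtimes K$. These are the maximally symmetric metrics of \cite{Jab}.

\subsection{Closed subgroups of algebraic groups}
By an \textit{algebraic group} we mean a subgroup of finite index in the real points of a linear algebraic group over $\R$. An amenable algebraic group decomposes as $\mathbf A=\mathbf B\rtimes K$, where $K$ is a maximal compact subgroup and $\mathbf B$ is the largest connected subgroup which is triangularizable over $\R$. We call $\mathbf B$ the \textit{triangular part}. It is completely solvable.

The first lemma is the classical semi-simple splitting. We construct it in the manner of \cite[Section 4.1]{Jab}.

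\begin{lemma}\label{lem:splitting}
Let $R$ be simply-connected and solvable, and let $C<\Aut(R)$ be compact. There is a closed subgroup $M<\Aut(R)$ containing $C$ such that $R\rtimes M$ is an amenable algebraic group. If $R$ is completely solvable, the triangular part of $R\rtimes M$ is $R\rtimes Z$ for a vector group $Z<M$.
\end{lemma}

\begin{proof}
Let $\mathbf H$ and $\mathbf R$ be the Zariski closures of $\Ad(R)C$ and $\Ad(R)$ in $\Aut(\mathfrak r)$. The group $\mathbf R$ is solvable, normal and cocompact in $\mathbf H$. By \cite{Mos}, $\mathbf H=M\ltimes\mathbf N$, where $\mathbf N<\mathbf R$ is the unipotent radical and $M$ is a reductive subgroup containing $C$. The group $Z=(M\cap\mathbf R)^\circ$ is the identity component of a torus, and is normal and cocompact in $M$. For $X\in\mathfrak r$ write
$$\ad X=Z_X+N_X,\qquad Z_X\in\mathfrak z,\quad N_X\in \operatorname{Lie}\mathbf N .$$
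The map $X\mapsto Z_X$ is linear and $M$-equivariant, and it vanishes on the nilradical of $\mathfrak r$.

Put $\mathfrak u=\{X-Z_X\mid X\in\mathfrak r\}\subset\mathfrak r\rtimes\mathfrak z$. Derivations of $\mathfrak r$ take values in the nilradical, so $\mathfrak u$ contains the derived algebra of $\mathfrak r\rtimes\mathfrak z$. It is therefore an $M$-invariant ideal, complementary to $\mathfrak z$. It is nilpotent, since $X-Z_X$ acts on $\mathfrak r$ by $N_X$. Thus $R\rtimes M=U\rtimes M$ with $U$ simply-connected and nilpotent. As an $M$-module, $\mathfrak u\cong\mathfrak r$, so $U\rtimes M$ is algebraic. It is amenable because $M$ is.

If $R$ is completely solvable, then the torus is split. So $Z$ is a vector group, and the triangular part is $U\rtimes Z=R\rtimes Z$.
\end{proof}

The next lemma is a form of the syndetic hull of Fried--Goldman \cite{FG} and Witte \cite{Wit}. We need it for closed subgroups which are neither discrete nor solvable.

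\begin{lemma}\label{lem:hull}
Let $D$ be a closed subgroup of an amenable algebraic group $\mathbf A$ with triangular part $\mathbf B$. Then $D/D^\circ$ is virtually polycyclic. Further, $D$ normalizes a connected subgroup $S_1<\mathbf B$ such that both $D$ and $S_1$ are cocompact in $\overline{S_1D}$. In particular, $\overline{S_1D}=S_1\rtimes C$ with $C$ compact, and $D$ has a model on $S_1$.
\end{lemma}

\begin{proof}
We may assume that $D$ is Zariski dense, as this only shrinks $\mathbf B$. Let $\mathbf R$ be the solvable radical of $\mathbf A^\circ$, so that $L=\mathbf A^\circ/\mathbf R$ is compact and semi-simple. The image of $D\cap\mathbf A^\circ$ in $L$ is Zariski dense, hence dense. It normalizes the image $L_1$ of $D^\circ$, so $L_1$ is a closed normal subgroup of $L$. The discrete amenable group $(D\cap\mathbf A^\circ)/D^\circ$ maps onto a dense subgroup of $L/L_1$. By the Tits alternative this subgroup is virtually solvable, which forces $L_1=L$. Therefore $D\cap\mathbf R$ is cocompact in $D$.

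Let $\mathbf E$ be the identity component of the Zariski closure of $D\cap\mathbf R$, and put $E=D\cap\mathbf E$. Then $E$ is normal and cocompact in $D$. As $E$ is closed in a connected solvable Lie group, $E/E^\circ$ is polycyclic \cite[Ch.~III]{Rag}. Its image in $D/D^\circ$ has finite index, which proves the first claim.

The group $\mathbf N=[\mathbf E,\mathbf E]$ is unipotent, and $[E,E]$ is Zariski dense in it. So $E\cap\mathbf N$ is cocompact in $\mathbf N$ \cite[Ch.~II]{Rag}, and $E\mathbf N$ is closed. Write $\mathbf E/\mathbf N=V\times T$, where $V$ is the image of the triangular part of $\mathbf E$ and $T$ is a compact torus. The projection of $E\mathbf N/\mathbf N$ to $V$ is closed, and is cocompact in its linear span $V_1$.

Let $S_1$ and $E_1$ be the preimages in $\mathbf E$ of $V_1$ and $V_1\times T$. Both are normalized by $D$, and $S_1$ is a connected subgroup of $\mathbf B$. The groups $E$ and $S_1$ are cocompact in $E_1$. Since $E$ is cocompact in $D$, the group $DE_1$ is closed and contains $D$ and $S_1$ as cocompact subgroups. The same is then true of $\overline{S_1D}$. The splitting theorem gives $C$, and dividing by the kernel of the action of $C$ on $S_1$ gives the model.
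\end{proof}

\begin{lemma}\label{lem:subgroup}
Let $S$ be completely solvable, $K<\Aut(S)$ compact, and $D<S\rtimes K$ closed. Then $D/D^\circ$ is virtually polycyclic. After conjugation by an element of $S$, the group $D$ is cocompact in $S_1\rtimes C$ for a connected subgroup $S_1<S$ and a closed subgroup $C<K$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:hull} inside the group $S\rtimes M$ of Lemma \ref{lem:splitting}. We obtain $S_1<S\rtimes Z$. The projection to $M$ sends $D$ into $K$, and so it sends $S_1$ to a relatively compact subgroup of the vector group $Z$. Thus $S_1<S$ and $\overline{S_1D}<S\rtimes K$. Now conjugate $C$ into $K$.
\end{proof}

\section{Proof of main result in the special case of totally disconnected groups}

It is convenient to work with a class which contains both the polycyclic groups and the connected ones.

\begin{defin}
A locally compact group $G$ is of type $\mathcal P$ if it has an open normal subgroup $W$ such that $W/G^\circ$ is compact and $G/W$ is virtually polycyclic.
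\end{defin}

By the solution of Hilbert's fifth problem, $W$ has a largest compact normal subgroup, and the quotient is a Lie group with finitely many components. So $G$ is of type $\mathcal P$ precisely when, modulo a compact normal subgroup, it is a Lie group with virtually polycyclic group of components. If $G$ is totally disconnected then $W$ is compact. In this case we let $h(G)$ be the Hirsch length of $G/W$, which does not depend on $W$.

\begin{thm}\label{thm:td}
Let $G$ be totally disconnected and let $H<G$ be a closed subgroup of type $\mathcal P$ which is cocompact or cofinite. Then $H$ is cocompact and $G$ is of type $\mathcal P$.
\end{thm}

The proof rests on two theorems of Shalom. A continuous cocycle $b$ for a unitary representation $\pi$ defines an affine action $\alpha(x)v=\pi(x)v+b(x)$. It vanishes in the reduced cohomology $\Hr(G,\pi)$ exactly when there are vectors $v_n$ with $\alpha(x)v_n-v_n\to0$ uniformly on compact sets. We call $\pi$ \textit{weakly mixing} if it has no non-zero finite-dimensional subrepresentation.

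\begin{thm}[Shalom]\label{thm:shalom}\
\begin{enumerate}
\item A compactly generated group without property (T) has a unitary representation with $\Hr\neq0$ \cite{Sh1}.
\item If $\Lambda$ is polycyclic and $\pi$ is weakly mixing, then $\Hr(\Lambda,\pi)=0$ \cite{Sh2}.
\end{enumerate}
\end{thm}

\begin{lemma}\label{lem:euclid}
Let $H<G$ be closed and cocompact, and suppose $H$ has a compact open normal subgroup $W$ with $H/W$ infinite and virtually polycyclic. Then $G$ has a continuous isometric action with unbounded orbits on a finite-dimensional Euclidean space.
\end{lemma}

\begin{proof}
Passing to a subgroup of finite index in $H$, we may assume that $H/W$ is polycyclic. As $H$ is unimodular, $G/H$ has an invariant probability measure. The group $G$ is amenable, compactly generated and non-compact, so it does not have property (T). Choose $\pi$ with $\Hr(G,\pi)\neq0$. Write $\pi=\pi_f\oplus\pi_w$, where $\pi_f$ is a Hilbert sum of finite-dimensional representations and $\pi_w$ is weakly mixing. We show that $\Hr(G,\pi_w)=0$.

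First, $\pi_w|_H$ is weakly mixing. Otherwise $H$ commutes with a non-zero orthogonal projection $Q$ of finite rank. Then
$$\int_{G/H}\pi_w(x)Q\pi_w(x)^{-1}\,dx$$
is a non-zero, positive, trace class operator commuting with $G$. An eigenspace for a positive eigenvalue is a finite-dimensional subrepresentation of $\pi_w$, a contradiction.

Let $\alpha$ be an affine action with linear part $\pi_w$. The set of $W$-fixed points is a non-empty closed affine subspace, on which $H/W$ acts with weakly mixing linear part. By Theorem \ref{thm:shalom}(2), $H$ has almost fixed points $v_n$. Choose a Borel section $s:G/H\to G$ with relatively compact image, and put
$$w_n=\int_{G/H}\alpha(s(y))v_n\,dy .$$
For $x$ in a compact subset of $G$, the elements $c(x,y)=s(xy)^{-1}xs(y)$ stay in a compact subset of $H$. By invariance of the measure,
$$\|\alpha(x)w_n-w_n\|\le\sup_y\|\alpha(c(x,y))v_n-v_n\|\longrightarrow0 .$$
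Thus $\Hr(G,\pi_w)=0$, and so $\Hr(G,\pi_f)\neq0$.

Reduced cohomology vanishes for a Hilbert sum when it vanishes for each summand. Hence some finite-dimensional summand has a cocycle which is not a coboundary. The associated action has no fixed point, so its orbits are unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:td}]
Suppose first that $H$ is cofinite, and let $U<G$ be a compact open subgroup. Both $H$ and $G$ are unimodular, and the $U$-orbit of $xH$ has measure $\mu_G(U)/\mu_H(H\cap x^{-1}Ux)$ for suitable Haar measures. Finite subgroups of a virtually polycyclic group have bounded order, so the compact subgroups of $H$ have bounded measure. Hence $U$ has finitely many orbits on $G/H$, and $H$ is cocompact.

Now we argue by induction on $h(H)$. If $h(H)=0$, then $G$ is compact. Otherwise, let $G_1$ be the kernel of the action given by Lemma \ref{lem:euclid}. Since a Lie group has no small subgroups, $G_1$ is open. The quotient $G/G_1$ is infinite and the image of $H$ has finite index in it. So $G/G_1$ is virtually polycyclic and $h(H\cap G_1)<h(H)$.

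As $G_1$ is open, $H\cap G_1$ is cocompact in $G_1$. By induction, $G_1$ has a compact open normal subgroup with virtually polycyclic quotient. That quotient has a largest finite normal subgroup. Its preimage $W$ is the largest compact normal subgroup of $G_1$, and so is normal in $G$. Thus $W$ is compact, open and normal in $G$, and $G/W$ is virtually polycyclic.
\end{proof}

\section{Proof of main result for general locally compact groups}

We first show that every envelope is of type $\mathcal P$. We then prove that a model is unique when it exists, and use this to build a model for each amenable group of type $\mathcal P$.

\subsection{The group of components}

\begin{prop}\label{prop:components}
Let $H<G$ be a closed subgroup of type $\mathcal P$ which is cocompact or cofinite. Then $G$ is of type $\mathcal P$.
\end{prop}

The image of $H$ in $G/G^\circ$ need not be closed. To control its closure we use the following fact: in a virtually polycyclic group $\Lambda$, every commensurated subgroup has a subgroup of finite index which is normal in $\Lambda$. Indeed, this holds for separable commensurated subgroups of any finitely generated group \cite{CKRW}, and all subgroups of $\Lambda$ are separable by Mal'cev's theorem.

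\begin{proof}
Let $p:G\to G/G^\circ$ be the projection and let $\bar H$ be the closure of $p(H)$. It is cocompact or cofinite in $G/G^\circ$. By Theorem \ref{thm:td}, it suffices to show that $\bar H$ is of type $\mathcal P$.

Let $W<H$ be open and normal, with $W/H^\circ$ compact and $\Lambda=H/W$ virtually polycyclic. Then $p(W)$ is compact. Take a compact open subgroup $U<G/G^\circ$ and put $H_U=H\cap p^{-1}(U)$. This group is commensurated in $H$, so its image in $\Lambda$ has a subgroup of finite index which is normal in $\Lambda$. Let $W_1$ be the preimage of that subgroup in $H$.

We have $W_1\subset H_UW$, so $\overline{p(W_1)}$ is a compact normal subgroup of $\bar H$. Also, $W_1\cap H_U$ has finite index in $H_U$, and $p(H_U)$ is dense in $\bar H\cap U$. So $\overline{p(W_1)}$ contains a closed subgroup of finite index in $\bar H\cap U$, and is therefore open in $\bar H$. The discrete group $\bar H/\overline{p(W_1)}$ is a quotient of $\Lambda$, as required.
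\end{proof}

\subsection{The uniqueness of $S$}

\begin{prop}\label{prop:unique}
Let $\phi:G\to S\rtimes K$ and $\phi':G\to S'\rtimes K'$ be models. There is an affine isomorphism $f:S\to S'$ with $\phi'(x)=f\phi(x)f^{-1}$ for all $x\in G$.
\end{prop}

\begin{proof}
We use the graph argument familiar from superrigidity, cf.\ \cite{Wit}. The homomorphism $(\phi,\phi')$ to $(S\times S')\rtimes(K\times K')$ is proper, so its image $D$ is closed. Apply Lemma \ref{lem:subgroup}. After conjugating $\phi$ and $\phi'$ by translations, $D$ is cocompact in $S_1\rtimes C$, with $S_1<S\times S'$ connected and $C<K\times K'$.

The projection $S_1\rtimes C\to S\rtimes K$ is copci on the cocompact subgroup $D$, and so it is copci. Hence $S_1\to S$ has compact kernel and cocompact image, which makes it an isomorphism. The same holds for $S_1\to S'$. Now $G$ preserves $S_1\subset S\times S'$ and both projections are $G$-equivariant. The resulting isomorphism $S\to S'$ is the map $f$.
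\end{proof}

\begin{remark}\label{rem:kernel}
All models of $G$ have the same kernel. This compact subgroup is therefore preserved by every automorphism of $G$.
\end{remark}

\subsection{Enlarging $G$ to find a completely solvable group}

\begin{prop}\label{prop:exist}
Every amenable group of type $\mathcal P$ has a model.
\end{prop}

\begin{proof}
We may assume that $G$ is a Lie group with $G/G^\circ$ virtually polycyclic. Choose subgroups
$$G^\circ=G_0\lhd G_1\lhd\dots\lhd G_m=G$$
with each quotient finite or infinite cyclic. We construct a model of each $G_i$ in turn.

\smallskip
\textit{The identity component.} Dividing by the largest compact normal subgroup, we may assume that $G_0$ has no non-trivial compact normal subgroup. Then its nilradical $N$ is simply-connected. By amenability, the Lie algebra of $G_0/N$ is the sum of an abelian algebra and a compact semi-simple one. So $G_0/N$ is the product of a vector group and a compact group. The preimage $R$ of the vector group is simply-connected, solvable, normal and cocompact. Thus $G_0=R\rtimes C$ with $C$ compact and acting faithfully on $R$. Lemmas \ref{lem:splitting} and \ref{lem:hull} give a model.

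\smallskip
\textit{Finite extensions.} Suppose $G_i$ has index $n$ in $G_{i+1}$ and has a model with target $S\rtimes K$. Inducing gives a continuous proper homomorphism
$$G_{i+1}\longrightarrow (S\rtimes K)^n\rtimes \mathrm{Sym}_n=S^n\rtimes(K^n\rtimes \mathrm{Sym}_n).$$
Its image has a model by Lemma \ref{lem:subgroup}.

\smallskip
\textit{Cyclic extensions.} Suppose $G_{i+1}=G_i\rtimes\langle t\rangle$ with $t$ of infinite order, and let $\phi:G_i\to S\rtimes K_1$ be a model. We may assume that $\phi(G_i)$ has dense projection to $K_1$. The map $x\mapsto\phi(txt^{-1})$ is another model. By Proposition \ref{prop:unique}, there is $f\in\Aff(S)$ with
$$\phi(txt^{-1})=f\phi(x)f^{-1}\qquad\mbox{for all }x\in G_i .$$
Let $\sigma\in\Aut(S)$ be the linear part of $f$. It normalizes $K_1$.

Let $\mathbf H$ be the Zariski closure in $\Aut(\mathfrak s)$ of the group generated by $K_1$ and $\sigma$. The compact group $K_1$ is algebraic, so it is normal in $\mathbf H$ with abelian quotient. Hence $\mathbf H$ is amenable. Write $\mathbf H=\mathbf B\rtimes K$, with $\mathbf B$ the triangular part and $K\supset K_1$ compact. Since $[\mathbf B,\mathbf H]\subset\mathbf B\cap K_1=1$, the group $\mathbf B$ is central. We can thus separate the compact part of $\sigma$:
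$$\sigma=e^Yk,\qquad k\in K,$$
where $Y$ is a derivation of $\mathfrak s$ which has real eigenvalues and commutes with $K$.

Put $S^+=S\rtimes\R$, with $\tau\in\R$ acting by $e^{\tau Y}$. The weights of the solvable algebra $\mathfrak s^+$ are linear, and they are real on $\mathfrak s$ and on $Y$. So $S^+$ is completely solvable. The group $K$ acts on $S^+$, trivially on the factor $\R$, and we may identify
$$S^+\rtimes K=\{(ye^{\tau Y}l,\tau)\mid y\in S,\ \tau\in\R,\ l\in K\}\subset\Aff(S)\times\R .$$
The formula $xt^n\mapsto(\phi(x)f^n,n)$ then defines a homomorphism $G_{i+1}\to S^+\rtimes K$. It restricts to the copci map $\phi:G_i\to S\rtimes K$ and induces the inclusion $\Z\to\R$ on the quotients. Hence it is copci.
\end{proof}

\subsection{Maximal symmetry for $\Gamma$}
We can now prove Theorem \ref{thm:main}. By Propositions \ref{prop:exist} and \ref{prop:unique}, $\Gamma$ has a model on a completely solvable group $S$, which is unique up to isomorphism. Being commable to $\Gamma$, the group $S$ is unimodular. Fix a maximal compact subgroup $K<\Aut(S)$ and a $K$-invariant, left-invariant metric $g$. Then $\Isom(S,g)=S\rtimes K$ by Theorem \ref{thm:GW}.

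Let $G$ be an envelope of $\Gamma$. It is amenable by Lemma \ref{lem:cofinite} and of type $\mathcal P$ by Proposition \ref{prop:components}. So it has a model $\phi:G\to S'\rtimes K'$. The subgroup $\phi(G)$ is cofinite in the amenable group $S'\rtimes K'$, and hence so is $\phi(\Gamma)$.

By Lemma \ref{lem:subgroup}, we may assume that $\phi(\Gamma)$ is cocompact in $S_1\rtimes C$, with $S_1<S'$ connected and $C<K'$. Then $S_1\rtimes C$ is cofinite in $S'\rtimes C$, so $S'/S_1$ has a finite invariant measure. Cofinite subgroups of connected solvable Lie groups are cocompact, by Mostow's theorem \cite[Ch.~III]{Rag}. Thus $S_1=S'$.

It follows that $\Gamma$ is cocompact in $G$ and that $\phi|_\Gamma$ is a model. By Proposition \ref{prop:unique}, $S'\cong S$. Conjugating $K'$ into $K$, we obtain a copci homomorphism $G\to\Isom(S,g)$. Its uniqueness is again Proposition \ref{prop:unique}. \qed

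\subsection{Proof of Theorem \ref{thm:comm}}
Let $H\to G$ be copci, with $G$ amenable. We claim that $H$ has a model on $S$ if and only if $G$ does. A model of $G$ pulls back to one of $H$. Conversely, suppose $H$ has a model on $S$. By Lemma \ref{lem:subgroup}, $H$ is of type $\mathcal P$, and so is its image in $G$. By Propositions \ref{prop:components} and \ref{prop:exist}, $G$ has a model on some $S'$. Pulling this back to $H$ and applying Proposition \ref{prop:unique} gives $S'\cong S$.

Part (1) follows by applying the claim along the chain and conjugating the compact group into $K$. If $S$ is unimodular, then every group commable to $S$ is amenable by Lemma \ref{lem:cofinite}, so (1) applies. Conversely, any group with a copci map to $S\rtimes K$ is commable to $S$. Lastly, a completely solvable group $S'$ commable to $S$ has models on both $S$ and $S'$, so $S'\cong S$. \qed

\section{Lattices in arbitrary Lie groups}

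We will need two further results.
\begin{itemize}
\item Every locally compact group $G$ has a minimal, strongly proximal action on a compact space whose kernel is the amenable radical of $G$ \cite{Fur2}.
\item Let $A\lhd G$ be closed and amenable and let $\Gamma<G$ be discrete. Then the closure of the image of $\Gamma$ in $G/A$ has amenable identity component. This is the Breuillard--Gelander extension \cite{BG} of Auslander's theorem.
\end{itemize}
The use of the second result below follows the treatment of the case $P=1$ in \cite{BFS}.

\subsection{Proof of Theorem \ref{thm:radical}}
We first recall why $P<A$. Let $B$ be a minimal, strongly proximal $G$-space with kernel $A$. Let $Q$ be the set of $P$-invariant probability measures on $B$. It is non-empty, compact and $\Gamma$-invariant. For $u\in C(B)$, define a continuous function on $G/\Gamma$ by
$$m_u(x\Gamma)=\min_{\nu\in xQ}\nu(u).$$
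Consider the probability measures $\mu$ on $B$ satisfying $\mu(u)\geq\int_{G/\Gamma}m_u$ for all $u$. They form a closed, $G$-invariant set. It is non-empty, as it contains $\int s(y)\nu\,dy$ for $\nu\in Q$ and a Borel section $s$. By strong proximality and minimality, it contains every point mass $\delta_b$.

If $u\geq0$ and $u(b)=0$, it follows that $m_u$ vanishes identically. So $Q$ contains a measure supported on the zero set of $u$. Shrinking this zero set to $b$ and using compactness gives $\delta_b\in Q$. Thus $P$ acts trivially on $B$, and $P<A$. As $\Gamma\cap A$ is amenable and normal in $\Gamma$, we get $\Gamma\cap A=P$.

Let $p:G\to G/A$ be the projection and put $H=\overline{p(\Gamma)}$. Then $H^\circ$ is amenable. Choose an open subgroup $V<H$ with $V/H^\circ$ compact. It is amenable and commensurated in $H$. So $\Gamma_V=\Gamma\cap p^{-1}(V)$ is commensurated in $\Gamma$, and it is amenable because it is discrete in the amenable group $p^{-1}(V)$. By hypothesis, $p(\Gamma_V)\cong\Gamma_V/P$ is finite. Since it is dense in $V$, the group $V$ is finite and $H$ is discrete.

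Consequently $\Gamma A$ is closed. So $\Gamma/P$ is a lattice in $G/A$, and $P$ is a lattice in $A$. By Theorem \ref{thm:main}, $P$ is cocompact in $A$. \qed

\subsection{Proof of Corollary \ref{cor:lie}}
The group $\bar L$ is semi-simple, with trivial center and no compact factors. The closure of the image $\Lambda$ of $\Gamma$ in $\bar L$ is cofinite, hence Zariski dense by Borel's theorem. Its identity component is then normal and amenable, and so trivial. Thus $\Lambda$ is a lattice in $\bar L$.

A commensurated amenable subgroup of $\Lambda$ is virtually solvable. The identity component of its Zariski closure is normal in $\bar L$, so the subgroup is finite. Also, $\Lambda$ has no non-trivial finite normal subgroup. Hence the kernel $P$ of $\Gamma\to\Lambda$ is the amenable radical of $\Gamma$. Being a discrete amenable subgroup of a connected Lie group, $P$ is virtually polycyclic, by the theorems of Tits and Mostow. So Theorem \ref{thm:radical} applies.

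Let $A$ be the amenable radical of an envelope $G$. By Theorem \ref{thm:main}, $A$ has a model. Its kernel $W$ is compact, and is normal in $G$ by Remark \ref{rem:kernel}. The quotient $A/W$ is a Lie group. An extension of a Lie group by a Lie group is a Lie group, so it remains to see that $G/A$ is one. Note that $G/A$ is an envelope of $\Lambda$ with trivial amenable radical.

In case (1), $G/A$ is quasi-isometric to the symmetric space $X$ of $\bar L$. Any compactly generated group quasi-isometric to $X$ has a copci homomorphism to $\Isom(X)$, once the factors of $X$ are suitably scaled. This is the quasi-isometric rigidity of symmetric spaces; see \cite{KL}, and \cite{Cor2} for the locally compact form. The kernel is trivial here, so $G/A$ is a Lie group.

In case (2), by \cite{BFS}, every envelope of $\Lambda$ agrees with $\Lambda$ or with $\bar L$ up to passing to subgroups of finite index and dividing by compact normal subgroups. The group $G/A$ and its open subgroups of finite index have no non-trivial compact normal subgroups. So again $G/A$ is a Lie group. \qed

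\subsection{Proof of Corollary \ref{cor:cayley}}
The automorphism group $G$ of the Cayley graph is a totally disconnected, cocompact envelope of $\Gamma$. By Theorem \ref{thm:td} or Corollary \ref{cor:lie}, it has a compact open normal subgroup $W$. The orbits of $W$ are finite and are permuted by $\Gamma$. As $\Gamma$ acts simply transitively on the vertices, each orbit is a simply transitive set for a finite subgroup of $\Gamma$. Since $\Gamma$ is torsion-free, the orbits are points. So $W$ is trivial and $G$ is discrete. \qed

\section{Constructing $S$ from algebraic data of $\Gamma$}

The group $S$ of Theorem \ref{thm:main} was built one cyclic extension at a time. By uniqueness, it can also be read off from any faithful integral representation.

By the Auslander--Swan theorem, we may take $\Gamma<GL_n(\Z)$. Let $\mathbf E$ be the identity component of its Zariski closure in $GL_n(\R)$. For $\gamma\in\Gamma\cap\mathbf E$, write $\gamma=\gamma_e\gamma_h\gamma_u$ for the real Jordan decomposition into elliptic, hyperbolic and unipotent parts. Then
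$$\mathfrak s\ \cong\ [\operatorname{Lie}\mathbf E,\operatorname{Lie}\mathbf E]+\operatorname{span}_\R\{\log(\gamma_h\gamma_u)\mid\gamma\in\Gamma\cap\mathbf E\}.$$
Indeed, in the proof of Lemma \ref{lem:hull} with $D=\Gamma$, the $V$-component of $\gamma$ is the image of $\gamma_h\gamma_u$. So the right side is the Lie algebra of $S_1$. As $\Gamma$ has a model on $S_1$, Proposition \ref{prop:unique} gives $S_1\cong S$.

\end{document}
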